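\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,geometry}
\usepackage[T1]{fontenc}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\mc}{\mathcal}\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[A Feldman--H\'ajek theorem for Hamiltonian PDE\lowercase{s}]{A Feldman--H\'ajek theorem for the transport of Gaussian measures by Hamiltonian PDE\lowercase{s}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a necessary and sufficient condition for the absolute continuity of a sufficiently regular Gaussian measure transported by any invertible map obeying the usual tame estimates. The condition involves only the linearised map at high frequencies, and it identifies the Lebesgue decomposition of the transported measure. We apply it in three contexts. For the nonlinear Schr\"odinger and wave equations on an arbitrary closed manifold, the measures are quasi-invariant in dimension $d\le3$ and become singular in dimension $d\ge4$. For the fractional BBM equation they are quasi-invariant exactly when the dispersion satisfies $\beta>1/2$. For the two-dimensional Euler equation they become singular at every nonzero time.
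\end{abstract}
\maketitle

\section{Introduction}
\subsection{The setting}
Since the work of Tzvetkov \cite{Tz}, the quasi-invariance of Gaussian measures has been proved for many Hamiltonian PDEs, by arguments adapted to each equation. For linear maps the problem has a complete solution, due to Feldman and H\'ajek \cite{Fe,Ha}. An invertible operator $A$ of the Cameron--Martin space produces an equivalent measure if $A^*A-1$ is Hilbert--Schmidt, and a singular one otherwise.

The classical nonlinear results of Ramer and Kusuoka \cite{Ra,Ku} give only a sufficient condition. They concern perturbations of the identity with values in the Cameron--Martin space and Hilbert--Schmidt derivative, which PDE flows seldom are. Genovese, Luc\`a and Tzvetkov \cite{GLT} treated the fractional BBM equation and the quintic NLS on the circle, and proposed their method as a step towards extending Ramer's theorem to such flows. Our aim is to prove such an extension, together with its converse, for measures of high regularity.

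Let $\{e_n\}_{n\ge1}$ be an orthonormal basis of a real Hilbert space and let $\Lambda e_n=\lambda_ne_n$, where $1\le\lambda_1\le\lambda_2\le\dots$ and $\lambda_n\simeq n^{1/d}$. We write $H^\sigma$ for the space with norm $\|u\|_\sigma=\|\Lambda^\sigma u\|_0$, and $P_N$ for the projection on the modes $\lambda_n\le N$. Let $\gamma_s$ be the law of
$$
\sum_{n\ge1}g_n\lambda_n^{-s}e_n ,
$$
with $g_n$ independent standard Gaussian variables. Its Cameron--Martin space is $H:=H^s$, and $\gamma_s(H^r)=1$ for $r:=s-d$. \emph{Adjoints, operator norms and Hilbert--Schmidt norms always refer to $H$.}

Let $k\ge1$ and let $O\subset H^k$ be open. A continuous map $F:O\to H^k$ is \emph{$k$-tame} if it is $C^2$ from $O\cap H^{\sigma+k}$ to $H^\sigma$ for all $\sigma\ge k$, and if each point of $O$ is the centre of a ball of $H^k$ on which, for all $\sigma\ge k$,
\begin{align}
\|F(u)\|_\sigma&\lesssim1+\|u\|_\sigma,\label{T0}\\
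\|DF(u)w\|_\sigma&\lesssim\|w\|_\sigma+\|u\|_{\sigma+k}\|w\|_k,\label{T1}\\
\|D^2F(u)(w,w')\|_\sigma&\lesssim\|w\|_{\sigma+k}\|w'\|_k+\|w\|_k\|w'\|_{\sigma+k}+\|u\|_{\sigma+k}\|w\|_k\|w'\|_k.\label{T2}
\end{align}
These are the bounds supplied by the standard energy method, for quasilinear as well as semilinear equations. They contain no smoothing.

\subsection{The criterion}
Let $\Phi:O\to O'$ be a bijection such that $\Phi$ and $\Psi:=\Phi^{-1}$ are $k$-tame. Set $N_j:=2^{2^j}$. For $u\in O$ and $j$ so large that $P_{N_j}u\in O$, define
$$
A_j(u):=D\Phi(P_{N_j}u),\qquad I_j:=P_{N_j^4}-P_{N_j^2},\qquad
K_j(u):=\big\|(A_j(u)^*A_j(u)-1)I_j\big\|_{\HS}.
$$
The operator $A_j(u)$ is bounded on $H$ by \eqref{T1}, and the projections $I_j$ partition the high frequencies. Let
\begin{equation}\label{G}
G:=\Big\{u\in O:\ \sum_{j\text{ large}}K_j(u)^2<\infty\Big\}.
\end{equation}
For a linear map this is exactly the Feldman--H\'ajek condition. We denote by $\gamma_s\circ\Phi$ the measure $E\mapsto\gamma_s(\Phi(E))$ on $O$.

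\begin{theorem}\label{TH:main}
There is $s_0=s_0(d,k)$ such that the following holds for $s\ge s_0$. The restriction of $\gamma_s\circ\Phi$ to $G$ is absolutely continuous with respect to $\gamma_s$, and its restriction to $O\setminus G$ is singular with respect to $\gamma_s$.
\end{theorem}

In the applications $\Phi_t$ is the flow at time $t$, and $O_t$ is the open set of data whose solution exists between the times $0$ and $t$. No global theory is needed. We say that $\gamma_s$ is \emph{quasi-invariant} if, for every $t$, the measures $\gamma_s\circ\Phi_t$ and $\gamma_s$ are equivalent on $O_t$. For a global flow this is the usual notion.

\subsection{The BBM equation}
For $\beta>0$ consider, on $\T=\R/2\pi\Z$,
\begin{equation}\label{BBM}
\partial_tu+\partial_t|D_x|^\beta u+\partial_xu+\partial_x(u^2)=0 .
\end{equation}
We give the mode $l\in\Z$ the weight $\lambda(l)=(1+|l|^{2s})^{1/2s}$, so that our $\gamma_{s+\beta/2}$ is the measure called $\gamma_s$ in \cite{GLT}. Quasi-invariance was proved for $\beta>4/3$ in \cite{Tz}, for $\beta>1$ in \cite{GLT}, and for $\beta=1$ in \cite{GLT2,Fo}; see also \cite{Me}. For $\beta<1$ the vector field loses derivatives, and the local theory relies on energy estimates \cite{LPS}.

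\begin{theorem}\label{TH:BBM}
Let $s$ be sufficiently large. If $\beta>1/2$, then $\gamma_s$ is quasi-invariant under \eqref{BBM}. If $0<\beta\le1/2$, then $\gamma_s\circ\Phi_t\perp\gamma_s$ for all but countably many $t$.
\end{theorem}

\subsection{The NLS and wave equations}
Let $M$ be a closed Riemannian manifold of dimension $d$ and let $\Lambda=(1-\Delta_M)^{1/2}$, acting on complex functions. For $\alpha>0$, $\kappa\ge0$ and a real valued polynomial $\mc P(u,\bar u)$, consider
\begin{equation}\label{NLS}
i\partial_tu=\Lambda^\alpha u+\Lambda^{-\kappa}\partial_{\bar u}\mc P(u,\bar u).
\end{equation}
The NLS equation corresponds to $(\alpha,\kappa)=(2,0)$. The wave equation $\partial_t^2v-\Delta_Mv+f(v)=0$ corresponds to $(\alpha,\kappa)=(1,1)$, through $u=v+i\Lambda^{-1}\partial_tv$.

\begin{theorem}\label{TH:NLS}
Let $s\ge s_0(d,\alpha,\kappa)$. If $d<2(\alpha+\kappa)$, then $\gamma_s$ is quasi-invariant under \eqref{NLS}. If $d\ge2(\alpha+\kappa)$ and the polynomial $\partial_{\bar u}^2\mc P$ is not zero, then $\gamma_s\circ\Phi_t\perp\gamma_s$ for almost every $t$.
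\end{theorem}

\begin{corollary}
Let $p\ge3$ be odd and $s$ large. On any closed manifold, $\gamma_s$ is quasi-invariant under
$$
i\partial_tu+\Delta_Mu=\pm|u|^{p-1}u,\qquad\text{or under}\qquad\partial_t^2v-\Delta_Mv\pm v^p=0,
$$
if and only if $d\le3$.
\end{corollary}

On tori, positive results were obtained for NLS in \cite{PTV,GLT} ($d=1$) and by Sun and Tzvetkov \cite{ST2,ST3} ($d=2,3$). For the wave equation they are in \cite{OT,GOTW,STX} ($d=2,3$). To our knowledge, neither general manifolds nor the dimensions $d\ge4$ had been treated. The corollary shows that this series of results cannot be continued beyond dimension three, however smooth the measure is.

\subsection{The Euler equation}
On $\T^2$, with $\Lambda=|D_x|$ acting on functions of mean zero, consider the vorticity equation
\begin{equation}\label{Euler}
\partial_tu+U[u]\cdot\nabla u=0,\qquad U[u]:=\nabla^\perp\Delta_x^{-1}u .
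\end{equation}
Its flow is global. Bedrossian and Latocca \cite{BL} showed that generic smooth Gaussian measures are not invariant. We prove a much stronger property of $\gamma_s$.

\begin{theorem}\label{TH:Euler}
For $s$ sufficiently large and every $t\ne0$, the flow of \eqref{Euler} satisfies $\gamma_s\circ\Phi_t\perp\gamma_s$.
\end{theorem}

\subsection{Comments on the method}
Conditionally on the modes below $N$, a tame map is affine, up to a tiny error, on all the modes up to a large power of $N$. Freezing low modes in this way is familiar from Bony's paralinearisation and from the random data theory of \cite{Br,DNY}. The difficulty is that the resulting linear map is far from the identity. At best it is close to a random rotation. Some such rotations preserve the measure exactly \cite{UZ}, but $D\Phi(u)$ need not even map $H$ into itself at a typical $u$.

We avoid this difficulty by revealing the coordinates one at a time. The logarithmic Sobolev inequality bounds the conditional entropy of the $n$-th coordinate by a logarithmic derivative \emph{in that coordinate only}. This derivative barely affects the low modes, hence the rotation, and it can be computed by a Gaussian integration by parts. The stopping argument that sums the entropies is in the spirit of \cite{KLS}. Singularity is detected by a quadratic statistic. Earlier singularity results for dispersive flows, specific to each model, are in \cite{OST,CT}.

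The exponent $s_0$ is large and we do not optimise it. Where the papers quoted above apply, they reach lower regularities and often give bounds on the density, which we do not. Other obstructions do occur at low regularity, as Coe and Tolomeo showed for the Szeg\H{o} equation \cite{CT}. We do not know whether the exceptional times in Theorems \ref{TH:BBM} and \ref{TH:NLS} reduce to $t=0$.

\subsection{Organisation of the paper}
Sections \ref{S:tame}--\ref{S:Euler} are deterministic. Section \ref{S:tame} contains the consequences of the tame estimates, and the next three sections study the set $G$ for the three models. The two halves of Theorem \ref{TH:main} are proved in Sections \ref{S:ac} and \ref{S:sing}, which use only Section \ref{S:tame}. The other theorems are deduced in Section \ref{S:end}.

\subsection{Notations}
We write $(\cdot,\cdot)$ and $|\cdot|$ for the scalar product and the norm of $H$. We set $f_n=\lambda_n^{-s}e_n$ and $u_n=(u,f_n)$, so that the $u_n$ are independent standard Gaussians under $\gamma_s$. Throughout, $N=N_j$ is large and $L=N^3$. With $P_{a,b}:=P_{N^b}-P_{N^a}$, we use the nested windows
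$$
\Delta:=P_{4L}-P_{L/2},\qquad I:=P_{2,4},\qquad J:=P_{3/2,5},\qquad\Pi:=P_{1,6}.
$$
A number, vector of $H$ or operator is \emph{negligible} if its norm is $O(N^{C-cs})$, where $c,C>0$ depend only on $d,k$ (and on $\alpha,\kappa$ in Section \ref{S:NLS}). We write $X\approx Y$ if $X-Y$ is negligible, and $\varepsilon_j$ for a negligible number. Implicit constants may depend on $s$, on the map and on the bounded set considered, but not on $j$.

A negligible quantity stays negligible when multiplied by a fixed power of $N$. In particular, for operators of rank $O(N^C)$ the notion is the same in the operator and Hilbert--Schmidt norms. Finitely many pairs $(c,C)$ occur, and we choose $s_0$ so that $r\ge10k$ and $cs-C\ge10d$ for all of them.

\section{Tame maps and frequency localisation}\label{S:tame}
We first recall why our flows are tame.

\begin{proposition}\label{P:tame}
The maps $\Phi_t:O_t\to O_{-t}$ are $k$-tame, with $k=d$ for \eqref{NLS} and $k=6$ for \eqref{BBM} and \eqref{Euler}. Near a point of $O_t$ the estimates hold for $\Phi_\tau$ uniformly in $\tau$ between $0$ and $t$.
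\end{proposition}
\begin{proof}
For \eqref{NLS}, apply Duhamel's formula, Gr\"onwall's lemma and the product estimate
\begin{equation}\label{prod}
\|fw\|_\sigma\lesssim\|f\|_k\|w\|_\sigma+\|f\|_\sigma\|w\|_k,\qquad\sigma\ge k,
\end{equation}
to the equation and to its first two variations, first with $\sigma=k$ and then with general $\sigma$.

The other two equations read $\partial_tu=L_0u+B(u,u)$, with $L_0$ skew-adjoint on every $H^\sigma$ and $B$ symmetric bilinear. For $\sigma\ge3$,
\begin{gather*}
\|B(u,w)\|_\sigma\lesssim\|u\|_{\sigma+1}\|w\|_3+\|u\|_3\|w\|_{\sigma+1},\qquad
|\langle B(u,u),u\rangle_\sigma|\lesssim\|u\|_3\|u\|_\sigma^2,\\
|\langle B(u,w),w\rangle_\sigma|\lesssim\|u\|_4\|w\|_\sigma^2+\|u\|_{\sigma+1}\|w\|_3\|w\|_\sigma .
\end{gather*}
For \eqref{Euler} this is the Kato--Ponce estimate \cite{KP}. For \eqref{BBM} it follows by symmetrising in Fourier variables, since the symbol $\xi/(1+|\xi|^\beta)$ is odd and Lipschitz. These bounds give the local theory, with continuity of the flow by the Bona--Smith argument \cite{BS}, and they give \eqref{T0}.

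The first variation solves $\partial_tw=L_0w+2B(u,w)$. The second solves the same equation with source $2B(w,w')$. Gr\"onwall's lemma, with $\sigma=3$ and then with general $\sigma$, yields \eqref{T1} and \eqref{T2}. The Taylor remainder of order two solves an equation of the same type and is estimated with the loss of three derivatives. This gives the $C^2$ property.
\end{proof}

We call $v$ \emph{$N$-smooth} if $\|v\|_\sigma\lesssim N^{(\sigma-r)_+}$ for all $\sigma$. If $u$ is bounded in $H^r$, then $P_Nu$ is $N$-smooth. By \eqref{T0}, so is its image under a tame map.

\begin{lemma}\label{L:loc}
Let $A=DF(v)$, where $v$ is $N$-smooth and lies in a ball on which \eqref{T1} holds. Then $\|A\|\lesssim N^{d+k}$ and $\|A(1-P_N)\|\lesssim1$. For fixed $1\le a<b$,
$$
P_{N^a}A(1-P_{N^b})\approx0,\qquad(1-P_{N^b})AP_{N^a}\approx0,
$$
even as operators from $H$ to $H^{s+1}$. Consequently, for fixed $1\le a'<a<b<b'$ and $\mc W\in\{A,A^*\}$,
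\begin{equation}\label{loc}
\mc WP_{a,b}\approx P_{a',b'}\mc WP_{a,b},\qquad\|\mc WP_{a,b}\|\lesssim1 .
\end{equation}
Moreover, for fixed $a\ge0$ and $s$ large,
\begin{equation}\label{dyad}
\|\Lambda^{-a}A\Delta\|\lesssim L^{-a}.
\end{equation}
\end{lemma}
\begin{proof}
The norm bounds and \eqref{dyad} are \eqref{T1} with $\sigma=s$ and $\sigma=s-a$. Taking $\sigma=k$ gives $\|P_{N^a}A(1-P_{N^b})\|\lesssim N^{(a-b)(s-k)}$. Taking $\sigma=2s$ gives
$$
\|(1-P_{N^b})AP_{N^a}\|\lesssim N^{-bs}(N^{as}+N^{s+d+k}).
$$
Passing to $H^{s+1}$ costs a factor at most $N^b$. These bounds and their adjoints imply \eqref{loc}.
\end{proof}

In particular $A^*AI\approx JA^*AI$, so that for $u\in O\cap H^r$
\begin{equation}\label{KJ}
K_j(u)\approx\|J(A_j^*A_j-1)I\|_{\HS}.
\end{equation}

Next we localise the problem. Take a ball $B'$ of $H^k$ such that the tame estimates hold for $\Psi$ on $2B'$, and $\Psi(2B')$ lies in a ball $B$ such that they hold for $\Phi$ on $2B$. Put
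$$
S:=\{g\in B':\|g\|_r<R\}.
$$
Countably many such sets cover $O'\cap H^r$. For $g\in S$ we write
$$
u=\Psi(g),\qquad A=A_j(u),\qquad\tilde A=D\Phi(\Psi(P_Ng)).
$$
Then $\|u\|_r\lesssim1$. By \eqref{T1}, the points $P_Nu$ and $\Psi(P_Ng)$ are at distance $O(N^{k-r})$ from $u$ in $H^k$, and $P_Ng$ and $\Phi(P_Nu)$ are equally close to $g$. Hence for $j\ge j_0(S)$ Lemma \ref{L:loc} applies to $A$, to $\tilde A$ and to their inverses $D\Psi(\Phi(P_Nu))$ and $D\Psi(P_Ng)$. The point of having two operators is that \emph{$A$ depends only on $P_Nu$, while $\tilde A$ depends only on $P_Ng$}.

\begin{lemma}\label{L:aff}
The following hold uniformly for $g\in S$.
\begin{itemize}
\item[(i)] $P_{N^7}(D\Phi(u)-\tilde A)\Pi\approx0$ and $(A-\tilde A)\Pi\approx0$.
\item[(ii)] Let $\mc W$ be a product of at most two factors among $A^{\pm1}$, $(A^*)^{\pm1}$, and let $\tilde{\mc W}$ be the same product for $\tilde A$. Then $\|\mc WJ\|\lesssim1$, $\mc WI\approx J\mc WI$ and $\mc WJ\approx\Pi\mc WJ\approx\tilde{\mc W}J$.
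\item[(iii)] $Ju\approx J\tilde A^{-1}\Pi g$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $v$ be $P_Nu$ or $\Psi(P_Ng)$, and let $w\in\Pi H$. By \eqref{T2} on the segment from $v$ to $u$,
$$
\|(D\Phi(u)-D\Phi(v))w\|_{r-k}\lesssim\|w\|_k+\|u-v\|_k\|w\|_r\lesssim N^{k-r}|w| .
$$
The norm of $P_{N^7}:H^{r-k}\to H$ is at most $N^{7(d+k)}$. This proves the first claim, and the same claim with $A$ in place of $\tilde A$. The second follows, since $(1-P_{N^7})D\Phi(v)\Pi\approx0$.

(ii) All claims but the last follow from \eqref{loc}, enlarging the window slightly at each factor. For the last, let $w\in P_{a,b}H$ with $1<a<b<6$. By (i) and \eqref{loc}, $(A-\tilde A)w\approx0$ and $(A-\tilde A)^*w\approx\Pi(A-\tilde A)^*w\approx0$. The inverses are handled with the identity $A^{-1}-\tilde A^{-1}=A^{-1}(\tilde A-A)\tilde A^{-1}$ and its analogue for the adjoints.

(iii) By Taylor's formula and \eqref{T2},
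$$
\|u-\Psi(P_Ng)-\tilde A^{-1}(1-P_N)g\|_{r-k}\lesssim N^{k-r}.
$$
Moreover $|J\Psi(P_Ng)|\le N^{-3s/2}\|\Psi(P_Ng)\|_{2s}\lesssim N^{d-s/2}$. Finally, \eqref{T1} with $\sigma=k$ gives
$|J\tilde A^{-1}(1-P_{N^6})g|\lesssim N^{5(s-k)-6(r-k)}$.
\end{proof}

In the next three sections $G_t$ is the set \eqref{G} for $\Phi_t$. We take $t>0$, negative times being identical. We fix $u\in O_t\cap H^r$ and write
$$
v(\tau)=\Phi_\tau(P_Nu),\qquad A_\tau=D\Phi_\tau(P_Nu),\qquad0\le\tau\le t.
$$
Uniformly in $\tau$, the function $v(\tau)$ is $N$-smooth, it tends to $\Phi_\tau u$ in $H^k$, and Lemma \ref{L:loc} applies to $A_\tau$.

\section{The linearised flow of the BBM equation}\label{S:BBM}
\begin{proposition}\label{P:BBM}
Let $u\in O_t\cap H^r$. If $\beta>1/2$, then $u\in G_t$. If $\beta\le1/2$ and $u\in G_t$, then $\int_0^t\partial_x\Phi_\tau u\,d\tau=0$.
\end{proposition}
\begin{proof}
Let $a(l)=l/(1+|l|^\beta)$ and $b=1+2v$. Then $\partial_\tau A_\tau=\mc BA_\tau$, with $\mc Bw=-ia(D_x)(bw)$. We complexify and use the coordinates $\lambda(l)^s\hat w(l)$, which identify $H$ with $\ell^2(\Z)$. Let $T_p$ be the shift by $p$. By \eqref{prod}, the modes $|p|>\sqrt N$ of $b$ contribute negligibly to $\mc B\Pi$. Therefore
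$$
\mc B\Pi\approx\sum_{|p|\le\sqrt N}\hat b(p)T_p\,\mu_p(l)\Pi,\qquad\mu_p(l):=-ia(l+p)\frac{\lambda(l+p)^s}{\lambda(l)^s}.
$$
The operator $\mc S:=\mc B+\mc B^*$ thus satisfies
$$
\Pi\mc S\Pi\approx\Pi\sum_{|p|\le\sqrt N}\hat b(p)T_p\,\eta_p(l)\Pi,\qquad\eta_p(l):=\mu_p(l)+\overline{\mu_{-p}(l+p)} .
$$
For $|l|\gtrsim N$, Taylor's formula gives $|\eta_p(l)|\lesssim|p||l|^{-\beta}$. If $\beta\le1/2$, it gives more precisely
\begin{equation}\label{eta}
\eta_p(l)=-i(2s+1-\beta)\,p\,|l|^{-\beta}+O(p^2|l|^{-2\beta}).
\end{equation}
By Lemma \ref{L:loc},
\begin{equation}\label{BBMid}
J(A_t^*A_t-1)I\approx\int_0^tJA_\tau^*\,\Pi\mc S\Pi\,A_\tau I\,d\tau .
\end{equation}
If $\beta>1/2$, then $\|\Pi\mc S\Pi\|_{\HS}^2\lesssim N^{1-2\beta}+\varepsilon_j$. This is summable in $j$, so $u\in G_t$ by \eqref{KJ}.

Let now $\beta\le1/2$, and set $\Theta_q=T_q|l|^{-\beta}\Pi$ for $|q|\le\sqrt N$. We have
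$$
\partial_\tau(A_\tau^*\Theta_qA_\tau)=A_\tau^*\big([\Theta_q,\mc B]+\mc S\Theta_q\big)A_\tau
$$
and
$$
\big|\mu_p(l)|l+p|^{-\beta}-\mu_p(l+q)|l|^{-\beta}\big|\lesssim(|p|+|q|)|l|^{-2\beta}.
$$
Hence $J([\Theta_q,\mc B]+\mc S\Theta_q)J\Lambda^{2\beta}$ has norm $O(1+|q|)$. Since $A_\tau\Delta\approx JA_\tau\Delta$, also in $H^{s+1}$, we get from \eqref{dyad}
$$
\Delta A_\tau^*\Theta_qA_\tau\Delta=\Delta\Theta_q\Delta+O((1+|q|)L^{-2\beta}).
$$
Inserting this and \eqref{eta} in \eqref{BBMid}, we obtain, in operator norm,
$$
\Delta(A_t^*A_t-1)\Delta=-2(2s+1-\beta)\sum_{|q|\le\sqrt N}\Big(\int_0^tiq\,\hat v(\tau,q)\,d\tau\Big)\Delta\Theta_q\Delta+O(L^{-2\beta}).
$$
Suppose that the $q$-th Fourier coefficient of $\int_0^t\partial_x\Phi_\tau u\,d\tau$ is not zero. Then the entries $(l+q,l)$ of this operator, for $L<l\le2L$, have modulus $\gtrsim L^{-\beta}$. Thus $K_j(u)\gtrsim L^{1/2-\beta}\ge1$ and $u\notin G_t$.
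\end{proof}

\section{A modified energy for the linearised NLS and wave equations}\label{S:NLS}
Set $m=\alpha+\kappa$. Let $\varphi_n$ be real orthonormal eigenfunctions of $\Lambda$, with eigenvalues $\lambda_n$, and use the complex coordinates $\lambda_n^s\int w\varphi_n$ on $H$. We split a real-linear operator as $X=X^++X^-$, with $X^+$ complex-linear and $X^-$ antilinear. Passing to either part does not increase the operator or Hilbert--Schmidt norm.

The linearised equation is $\partial_\tau A_\tau=(-i\Lambda^\alpha+\mc B)A_\tau$, where
$$
\mc Bw=-i\Lambda^{-\kappa}(Vw+W\bar w),\qquad V=\partial_u\partial_{\bar u}\mc P(v),\qquad W=\partial_{\bar u}^2\mc P(v).
$$
The functions $V$, $W$ and their first two time derivatives are $O(1)$ in $H^k$ and $O(N^C)$ in $H^s$. By \eqref{prod}, multiplication by any of them is uniformly bounded from $\Pi H^\sigma$ to $H^\sigma$, for $\sigma=s$ and $\sigma=s-m/2$. In particular $\tilde{\mc B}:=\Pi\Lambda^{-m/2}\mc B\Lambda^{m/2}\Pi$ and $\partial_\tau\tilde{\mc B}$ are uniformly bounded.

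The following identity is a linear version of the modified energies of \cite{PTV,OT}. No small divisor appears in it.

\begin{lemma}\label{L:nf}
There are operators $\tilde Q_\tau,\tilde R_\tau$ on $\Pi H$, uniformly bounded together with their first time derivatives, such that $Q=\Lambda^{-m/2}\tilde Q\Lambda^{-m/2}$ and $R=\Lambda^{-m/2}\tilde R\Lambda^{-m/2}$ satisfy
\begin{equation}\label{nf}
J(A_t^*A_t-1)I\approx J\Big(Q_0-A_t^*Q_tA_t+\int_0^tA_\tau^*R_\tau A_\tau\,d\tau\Big)I .
\end{equation}
The matrix of $Q^-$ is $q^-_{nl}W_{nl}$, where $W_{nl}=\int W\varphi_n\varphi_l$ and $q^-_{nl}\simeq\lambda_n^{-m}$ for $\lambda_n\simeq\lambda_l$.
\end{lemma}
\begin{proof}
Put $\rho_{nl}=\lambda_n^{s-\kappa}\lambda_l^{-s}$ and $V_{nl}=\int V\varphi_n\varphi_l$. Then
$$
((\mc B+\mc B^*)z)_n=-i\sum_l\big((\rho_{nl}-\rho_{ln})V_{nl}z_l+(\rho_{nl}+\rho_{ln})W_{nl}\bar z_l\big).
$$
For indices in the window $\Pi$ define
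$$
(Qz)_n=\sum_l\big(q^+_{nl}V_{nl}z_l+q^-_{nl}W_{nl}\bar z_l\big),\q\qquad q^\pm_{nl}=\frac{\rho_{nl}\mp\rho_{ln}}{\lambda_n^\alpha\mp\lambda_l^\alpha},
$$
with $q^+$ extended by continuity. Then $Q$ is self-adjoint and $i\Lambda^\alpha Q-Qi\Lambda^\alpha=-\Pi(\mc B+\mc B^*)\Pi$.

With $x=\log(\lambda_n/\lambda_l)$ we have $q^\pm_{nl}=(\lambda_n\lambda_l)^{-m/2}\cosh(sx)h^\pm(x)$, where
$$
h^+(x)=\frac{\sinh((s-\kappa/2)x)}{\sinh(\alpha x/2)\cosh(sx)},\qquad h^-(x)=\frac{\cosh((s-\kappa/2)x)}{\cosh(\alpha x/2)\cosh(sx)}
$$
are Schwartz functions. The matrices $\cosh(sx)V_{nl}$ and $\cosh(sx)W_{nl}$ are the symmetrisations of those of the multiplications by $V$ and $W$ on $\Pi H$, so they are bounded. By Fourier inversion, multiplying the entries by $h^\pm(x)$ amounts to integrating conjugations by the unitary matrices $\Lambda^{i\theta}$ against an integrable weight. Hence $\tilde Q$ is bounded, and for the same reason so are $\partial_\tau\tilde Q$ and $\partial_\tau^2\tilde Q$.

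Finally we differentiate $JA_\tau^*(1+Q_\tau)A_\tau I$. We use $A_\tau J\approx\Pi A_\tau J$ and $\|\mc B\|\lesssim N^C$. This gives \eqref{nf} with $\tilde R=\partial_\tau\tilde Q+\tilde Q\tilde{\mc B}+\tilde{\mc B}^*\tilde Q$.
\end{proof}

\begin{proposition}\label{P:NLS}
If $d<2m$, then $O_t\cap H^r\subset G_t$. If $d\ge2m$, $u\in O_T\cap H^r$ and the function $\partial_{\bar u}^2\mc P(u)$ is not identically zero, then $\mc T:=\{t\in[0,T]:u\in G_t\}$ has Lebesgue measure zero.
\end{proposition}
\begin{proof}
Let $d<2m$. By H\"older's inequality for Schatten norms,
$$
\|Q\|_{\HS}^2+\|R\|_{\HS}^2\lesssim\sum_{\lambda_n>N}\lambda_n^{-2m}\lesssim N^{d-2m}.
$$
So $u\in G_t$ by \eqref{nf} and \eqref{KJ}.

Let $d\ge2m$. For an operator $X_\tau$ on $\Pi H$ write $\hat X_\tau=e^{i\tau\Lambda^\alpha}X_\tau e^{-i\tau\Lambda^\alpha}$. Set
$$
Y_\tau=L^{m/2}e^{i\tau\Lambda^\alpha}\Lambda^{-m/2}\Pi A_\tau\Delta .
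$$
By \eqref{dyad}, $Y$ is bounded. Also $\partial_\tau Y\approx\hat{\tilde{\mc B}}Y$, so $\partial_\tau Y$ is bounded. Moreover
\begin{equation}\label{YQY}
L^m\Delta A_\tau^*Q_\tau A_\tau\Delta=Y_\tau^*\hat{\tilde Q}_\tau Y_\tau,
\end{equation}
and the same holds for $R$.

Suppose that $X_\tau$ is antilinear and bounded, with bounded derivative. The entries of $\hat X_\tau$ are $X_{nl}e^{i\tau(\lambda_n^\alpha+\lambda_l^\alpha)}$. The operator with entries $X_{nl}/(\lambda_n^\alpha+\lambda_l^\alpha)$ equals $\int_0^\infty e^{-\theta\Lambda^\alpha}Xe^{-\theta\Lambda^\alpha}d\theta$, so its norm is at most $N^{-\alpha}\|X\|$. An integration by parts therefore gives
\begin{equation}\label{osc}
\sup_{t\le T}\Big\|\int_0^tZ_\tau\hat X_\tau Z'_\tau\,d\tau\Big\|\lesssim N^{-\alpha}
\end{equation}
whenever $Z,Z'$ and their derivatives are bounded. We use this twice.

First, $Y_0^-=0$ and $\partial_\tau Y^-\approx\hat{\tilde{\mc B}}{}^+Y^-+\hat{\tilde{\mc B}}{}^-Y^+$. By \eqref{osc} and Gr\"onwall's lemma, $\sup_\tau\|Y^-_\tau\|\to0$ as $j\to\infty$. Hence the antilinear parts of $Y^*\hat{\tilde Q}{}^+Y$ and $Y^*\hat{\tilde R}{}^+Y$ tend to zero uniformly.

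Second, \eqref{osc} and the density of $C^1$ in $L^1$ show that $\int_0^T\phi\,Y^*\hat{\tilde Q}{}^-Y\,d\tau\to0$ in norm for every fixed $\phi\in L^1(0,T)$. The same holds for $\tilde R$.

We now integrate \eqref{nf} over $t\in\mc T$. We use $\phi=1_{\mc T}$ for the term in $Q$ and $\phi(\tau)=|\mc T\cap[\tau,T]|$ for the term in $R$. This gives, in operator norm,
\begin{equation}\label{avg}
L^m\int_{\mc T}\big(\Delta(A_t^*A_t-1)\Delta\big)^-dt=|\mc T|\,L^m\Delta Q_0^-\Delta+o(1).
\end{equation}
We multiply by $L^{-d/2}$ and take Hilbert--Schmidt norms, recalling that $\Delta$ has rank $O(L^d)$. On the left, $L^{m-d/2}\|\Delta(A_t^*A_t-1)\Delta\|_{\HS}$ is bounded, by \eqref{nf} and \eqref{YQY}. It tends to zero for $t\in\mc T$, because $K_j\to0$ and $d\ge2m$. By dominated convergence,
\begin{equation}\label{TW}
|\mc T|^2\,L^{-d}\sum_{L/2<\lambda_n,\lambda_l\le4L}|W_{nl}(0)|^2\longrightarrow0 .
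\end{equation}

On the other hand, $W(0)\to\partial_{\bar u}^2\mc P(u)$ in $C^2$. The local Weyl law \cite{Ho} gives $\sum_{L<\lambda_n\le2L}\varphi_n(x)^2\simeq L^d$ uniformly in $x$. For these $n$,
$$
\|(1-\Delta)(W\varphi_n)\|_{L^2}\lesssim L^{-2}\|[\Lambda^2,W]\varphi_n\|_{L^2}\lesssim L^{-1},
$$
where $\Delta$ is the spectral window. So the sum in \eqref{TW} is $\gtrsim L^d$, and $|\mc T|=0$.
\end{proof}

\section{The linearised flow of the Euler equation}\label{S:Euler}
Let $X_\tau$ be the area preserving flow of the velocity of a solution $u(\tau)$ of \eqref{Euler}. A solution of the linearised equation satisfies
$$
w(\tau)\circ X_\tau=w_0-\int_0^\tau(U[w]\cdot\nabla u)\circ X_{\tau'}\,d\tau'.
$$
Composition with $X_\tau^{\pm1}$ and multiplication by $\nabla u$ are bounded on $H^\sigma$ for $|\sigma|\le2$, and $U$ gains one derivative. Gr\"onwall's lemma then gives
\begin{equation}\label{transp}
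\|w(\tau)-w_0\circ X_\tau^{-1}\|_\sigma\lesssim\|w_0\|_{\sigma-1},\qquad\sigma=-1,0,1,
\end{equation}
with constants depending only on $\sup_\tau\|u(\tau)\|_6$ and on the length of the time interval.

\begin{proposition}\label{P:Euler}
Let $u\in H^r$ and $t\neq0$.
\begin{itemize}
\item[(i)] If $u\in G_t$, then $DX_t$ is the identity matrix everywhere.
\item[(ii)] If $DX_t$ is the identity, then the derivative of $u\mapsto DX_t$ at $u$ is nonzero in some direction $e_n$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) If $DX_t$ is orthogonal everywhere, then $X_t$ is an isometry homotopic to the identity, hence a translation. Suppose that it is not. Since $\det DX_t=1$, there are $\theta>1$, $\xi\in\Z^2$ and a real trigonometric polynomial $\chi$ with
$$
\int\chi^2|DX_t^{-T}\xi|^2>\theta^2|\xi|^2\int\chi^2 .
$$
Take $w_0=\chi\cos(L\xi\cdot x)$. It lies in $IH$ for large $j$, and $\|w_0\|_\sigma\sim(L|\xi|)^\sigma\|w_0\|_0$. The flows associated with the data $P_Nu$ converge to $X_t$ in $C^1$. So \eqref{transp} gives $\|A_tw_0\|_0\sim\|w_0\|_0$ and $\|A_tw_0\|_1\ge\theta\|w_0\|_1$ for large $j$. By interpolation,
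$$
\|A_tw_0\|_s\ge\|A_tw_0\|_1^s\|A_tw_0\|_0^{1-s}\ge(\theta^s-o(1))\|w_0\|_s .
$$
Thus $K_j(u)$ does not tend to zero, and $u\notin G_t$.

(ii) We use a computation from the study of the exponential map in \cite{EMP}. Since $X_\tau$ preserves area, the variation of $X_t$ in the direction $w_0$ is $DX_t\nabla^\perp h$, where
$$
h=\int_0^t(\Delta_x^{-1}w(\tau))\circ X_\tau\,d\tau .
$$
If the variation of $DX_t$ vanishes, then $\nabla^\perp h$ is constant. Hence the periodic function $h$ is constant, and $\int hw_0=0$. But by \eqref{transp},
$$
\int hw_0=-\int_0^t\|w_0\circ X_\tau^{-1}\|_{-1}^2\,d\tau+O(\|w_0\|_{-1}\|w_0\|_{-2}),
$$
and $\|w_0\circ X_\tau^{-1}\|_{-1}\simeq\|w_0\|_{-1}$. This is not zero for $w_0=e_n$ with $n$ large.
\end{proof}

\section{Absolute continuity}\label{S:ac}
In this section we prove the first half of Theorem \ref{TH:main}. We begin with a general lemma.

\begin{lemma}\label{L:ent}
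Let $u=(u_n)_{n\ge1}$ be a random sequence with law $\mu$, whose finite dimensional marginals have Lebesgue densities. Let $\mc F_n=\sigma(u_1,\dots,u_n)$. Suppose that for each $n>n_0$ there is a square integrable random variable $\zeta_n$ with
\begin{equation}\label{ibp}
\E\,\partial_n\phi(u_1,\dots,u_n)=\E\,[\phi(u_1,\dots,u_n)\zeta_n],\qquad\phi\in C^1_c(\R^n).
\end{equation}
Let $\Omega_n\in\mc F_{n-1}$ be decreasing events such that
\begin{equation}\label{fisher}
\sum_{n>n_0}\E\,[1_{\Omega_n}(\zeta_n-u_n)^2]<\infty .
\end{equation}
Then the restriction of $\mu$ to $\bigcap_n\Omega_n$ is absolutely continuous with respect to the standard Gaussian product measure.
\end{lemma}
\begin{proof}
Let $p_n$ be the conditional density of $u_n$ given $\mc F_{n-1}$, with respect to the standard Gaussian law $\gamma^1$ on $\R$. By \eqref{ibp}, the joint Lebesgue density $\rho$ of $(u_1,\dots,u_n)$ satisfies $\partial_n\rho=-\E[\zeta_n|\mc F_n]\rho\in L^1$. Hence $p_n$ is almost surely a locally absolutely continuous function of $u_n$, with $p_n'=(u_n-\E[\zeta_n|\mc F_n])p_n$. Gross's inequality \cite{Gr} states that $\int p\log p\,d\gamma^1\le\frac12\int(p')^2/p\,d\gamma^1$ for a probability density $p$. With Jensen's inequality it gives
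$$
h_n:=\int p_n\log p_n\,d\gamma^1\le\tfrac12\E[(\zeta_n-u_n)^2|\mc F_{n-1}].
$$

Define a probability measure $\mu'$ as follows. Its first $n_0$ coordinates have the same law $\mu_0$ as under $\mu$. For $n>n_0$, its $n$-th conditional density is $p_n$ on $\Omega_n$ and $1$ outside $\Omega_n$. As the events decrease, $\mu'$ and $\mu$ agree on the $\mc F_n$-measurable subsets of $\Omega_n$. They therefore agree on $\bigcap_n\Omega_n$.

By the chain rule, the entropy of any finite dimensional marginal of $\mu'$ relative to that of $\mu_0\otimes\gamma^1\otimes\gamma^1\otimes\cdots$ is at most $\sum_n\E[1_{\Omega_n}h_n]$, which is finite. The corresponding densities form a uniformly integrable martingale. So $\mu'$ is absolutely continuous with respect to this product measure, and $\mu_0$ has a density.
\end{proof}

Fix $S$ as in Section \ref{S:tame}, and let $g_*$ be the centre of $B'$. Let $0\le\chi\le1$ be a smooth function of $\|g-g_*\|_k^2$ and $\|g\|_r^2$, vanishing unless $g\in\frac12B'$ and $\|g\|_r\le R/2$. Countably many sets $\{\chi>0\}$ of this kind cover $O'\cap H^r$, and we discard those of measure zero. We apply the lemma to $u=\Psi(g)$, where $g$ has the law proportional to $\chi^2\gamma_s$. Expectations for this law are denoted by $\E_\chi$.

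The next proposition constructs a vector field along which $u_n$ moves with unit speed, while $u_1,\dots,u_{n-1}$ stay exactly fixed.

\begin{proposition}\label{P:Z}
Let $j\ge j_0$, with $j_0$ large, and let $N^2<\lambda_n\le N^4$. Put $P=P_{N^6}$ and let $E_n$ be the projection on the span of $f_1,\dots,f_n$. For $g\in S$ the operator $E_nD\Psi(g)P$ maps onto $E_nH$. There is a vector field $Z_n:S\to PH$, of class $C^1$ in $Pg$, such that
$$
E_nD\Psi(g)Z_n=f_n,\qquad Z_n\approx\Pi\tilde Af_n,\qquad\operatorname{div}Z_n:=\sum_{\lambda_l\le N^6}\partial_l(Z_n,f_l)\approx0 .
$$
Here $\partial_l$ is the derivative in $g$ in the direction $f_l$.
\end{proposition}
\begin{proof}
Since $g$ and $u$ are bounded in $H^r$, the derivatives of $\Psi$ at $g$ and of $\Phi$ at $u$ satisfy
\begin{equation}\label{low}
\|DF\,w\|_\sigma\lesssim\|w\|_\sigma,\qquad\|D^2F(w,w')\|_\sigma\lesssim\|w\|_{\sigma+k}\|w'\|_{\sigma+k},\qquad k\le\sigma\le r-k.
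\end{equation}
By the chain rule, on $E_nH$ we have
$$
E_nD\Psi(g)PD\Phi(u)=1-\mc E,\qquad\mc E:=E_nD\Psi(g)(1-P)D\Phi(u)E_n .
$$
Its derivative is
$$
\partial_l\mc E\,w=E_nD^2\Psi\big(f_l,(1-P)D\Phi\,w\big)+E_nD\Psi(1-P)D^2\Phi(D\Psi f_l,w).
$$
The norm of $E_n:H^k\to H$ is at most $N^{4(s-k)}$. The norms of $1-P:H^{r-k}\to H^{2k}$ and $1-P:H^{r-2k}\to H^k$ are at most $N^{-6(r-3k)}$. By \eqref{low},
$$
\|\mc E\|+\|\partial_l\mc E\|\lesssim N^{4(s-k)-6(r-3k)},
$$
which is negligible. So $1-\mc E$ is invertible, and this proves the surjectivity. Define
$$
h=(1-\mc E)^{-1}f_n,\qquad Z_n=PD\Phi(u)h .
$$
Then $E_nD\Psi(g)Z_n=f_n$, $h\approx f_n$ and $\partial_lh\approx0$. We also have $\|PD\Phi(u)E_n\|\lesssim N^{6(d+k)}$ by \eqref{low}. Hence $Z_n\approx P\tilde Af_n\approx\Pi\tilde Af_n$, by Lemma \ref{L:aff}(i) and \eqref{loc}.

Finally, $\partial_l(Z_n,f_l)\approx(D^2\Phi(D\Psi f_l,h),f_l)$. By \eqref{low}, the modulus of the right side is at most
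$$
\lambda_l^{s-k}\|D^2\Phi(D\Psi f_l,h)\|_k\lesssim\lambda_l^{s-k}\|f_l\|_{2k}\|h\|_{2k}=\lambda_l^k\|h\|_{2k}.
$$
This is negligible, because $\|f_n\|_{2k}\le N^{2(2k-s)}$. The divergence has $O(N^{6d})$ terms, so it is negligible too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH:main}, first part]
Fix $(1-P)g$. By Proposition \ref{P:Z}, the map $Pg\mapsto E_n\Psi(g)$ is a submersion. So the finite dimensional marginals of $u$ have densities.

The derivative of $\phi(E_n\Psi(g))$ along $Z_n$ is $\partial_n\phi$. A Gaussian integration by parts in the finitely many variables $Pg$ gives \eqref{ibp} under $\E_\chi$, with
$$
\zeta_n=(Z_n,Pg)-\operatorname{div}Z_n-2\chi^{-1}D\chi\cdot Z_n .
$$
By \eqref{T1} with $\sigma=r$,
$$
|D\chi\cdot Z_n|\lesssim\|Z_n\|_r\lesssim\|\tilde Af_n\|_r+\varepsilon_j\lesssim\lambda_n^{-d}+\varepsilon_j .
$$
Because of the weight $\chi^2$, the last term of $\zeta_n$ has second moment $O(\lambda_n^{-2d}+\varepsilon_j)$. This is summable in $n$.

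Since $|Pg|\lesssim N^{6d}$, Proposition \ref{P:Z} and Lemma \ref{L:aff}(iii) give
$$
(Z_n,Pg)-\operatorname{div}Z_n-u_n\approx(y_n,\Pi g),\qquad y_n:=\Pi\big(\tilde A-(\tilde A^*)^{-1}\big)f_n .
$$
We have $y_n=\Pi(\tilde A^*)^{-1}(\tilde A^*\tilde A-1)f_n$ and $\|\tilde A^{-1}\Pi\|\lesssim1$. Therefore
\begin{equation}\label{yn}
\sum_{N^2<\lambda_n\le N^4}|y_n|^2\lesssim\tilde K_j^2,\qquad\tilde K_j:=\|(\tilde A^*\tilde A-1)I\|_{\HS}.
\end{equation}
Both $y_n$ and $\tilde K_j$ are functions of $P_Ng$, and we extend them by zero outside $P_N(S)$. On $S$ we have $\tilde K_j\approx K_j(u)$, by Lemma \ref{L:aff}(ii).

Fix $\ell>0$. For $N_j^2<\lambda_n\le N_j^4$ let
$$
\Omega_n=\Big\{\sum_{i=j_0}^jK_i(u)^2\le\ell\Big\}.
$$
This event depends only on $P_{N_j}u$, so it belongs to $\mc F_{n-1}$. On $S$ it is contained in
$$
\tilde\Omega_j=\Big\{\sum_{i=j_0}^j\tilde K_i^2\le\ell'\Big\},
$$
where $\ell'=2\ell+C$ does not depend on $j$. The event $\tilde\Omega_j$ depends only on $P_{N_j}g$, which is independent of $\Pi g$ under $\gamma_s$. Hence
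$$
\E_\chi[1_{\Omega_n}(y_n,\Pi g)^2]\lesssim\int1_{\tilde\Omega_j}(y_n,\Pi g)^2\,d\gamma_s=\int1_{\tilde\Omega_j}|y_n|^2\,d\gamma_s .
$$
By \eqref{yn}, the sum of these quantities over $n$ is $\lesssim\int\sum_j1_{\tilde\Omega_j}\tilde K_j^2\,d\gamma_s\le\ell'$. This proves \eqref{fisher}.

The law of $u$ is proportional to $\chi(\Phi(u))^2\,(\gamma_s\circ\Phi)(du)$. By Lemma \ref{L:ent}, its restriction to $\{\sum_{j\ge j_0}K_j^2\le\ell\}$ is absolutely continuous with respect to $\gamma_s$. We conclude by letting $\ell\to\infty$ and taking the union over the countable family of cut-offs.
\end{proof}

\section{Singularity}\label{S:sing}
We use the strong law for martingales in the following form. Let $\mc G_j$ be a filtration, let $t_j$ be $\mc G_j$-measurable and let $\xi_j$ be $\mc G_{j+1}$-measurable. Suppose that, given $\mc G_j$, the variable $\xi_j$ has mean zero and variance $O(t_j^2)$. Then
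\begin{equation}\label{lln}
\frac{\sum_{j\le p}\xi_j}{\sum_{j\le p}t_j^2}\xrightarrow[p\to\infty]{}0\qquad\text{almost surely on }\Big\{\sum_jt_j^2=\infty\Big\}.
\end{equation}
Indeed, the martingale $\sum_j\xi_j/(1+\sum_{i\le j}t_i^2)$ is bounded in $L^2$, and Kronecker's lemma applies.

\begin{proof}[Proof of Theorem \ref{TH:main}, second part]
If $P_Nu\in O$, put $C_j=(A_j^*A_j)^{-1}$ and $D_j=J(C_j-1)I$. Otherwise put $D_j=0$. Define
$$
t_j=\|D_j\|_{\HS},\qquad\xi_j(u)=(Ju,D_jIu)-\tr D_j .
$$
Let $\mc N$ be the set of $u$ for which, along at least one residue class of $j$ modulo $3$, we have $\sum t_j^2=\infty$ and the quotient in \eqref{lln} tends to $1$.

The operator $D_j$ depends only on $P_{N_j}u$, and $\xi_j$ depends only on $P_{N_{j+3}}u$. Under $\gamma_s$, given $P_{N_j}u$, the variable $\xi_j$ has mean zero and variance at most $2t_j^2$. By \eqref{lln}, $\gamma_s(\mc N)=0$. It remains to show that $u=\Psi(g)$ belongs to $\mc N$ for $\gamma_s$-almost every $g\in S$ such that $u\notin G$.

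By Lemma \ref{L:aff}(ii),
$$
(A^*A-1)I=-A^*A(C_j-1)I\approx-A^*AJD_j .
$$
So $K_j(u)\lesssim t_j+\varepsilon_j$. If $u\notin G$, the series $\sum t_j^2$ therefore diverges along some residue class.

Let $\tilde C_j,\tilde D_j,\tilde t_j$ be defined with $\tilde A$ in place of $A$. They are functions of $P_Ng$. Put $\Gamma=\tilde A^{-1}\Pi$ and
$$
\tilde\xi_j=(\Gamma g,\tilde D_j\Gamma g)-\tr(\tilde D_j\Gamma\Gamma^*),
$$
and set $\tilde\xi_j=\tilde t_j=0$ if $P_Ng\notin P_N(S)$. Recall that $\|\Gamma\|\lesssim1$. Under $\gamma_s$, given $P_{N_j}g$, the variable $\tilde\xi_j$ has mean zero and variance $O(\tilde t_j^{\,2})$. It depends only on $P_{N_{j+3}}g$. So \eqref{lln} holds for $(\tilde\xi_j,\tilde t_j)$ along each residue class.

On $S$, Lemma \ref{L:aff} gives
$$
D_j\approx\tilde D_j,\qquad Ju\approx J\Gamma g,\qquad\Gamma\Gamma^*J\approx\tilde C_jJ .
$$
All these objects have size $O(N^C)$. Hence $t_j^2\approx\tilde t_j^{\,2}$ and
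$$
\xi_j(u)\approx\tilde\xi_j+\tr\big(\tilde D_j(\tilde C_j-1)\big)=\tilde\xi_j+\tr\big(I(\tilde C_j-1)J(\tilde C_j-1)I\big)=\tilde\xi_j+\tilde t_j^{\,2}.
$$
The negligible errors are summable in $j$. Along a residue class on which $\sum t_j^2=\infty$, the quotient $\sum\xi_j/\sum t_j^2$ thus tends to $1$ for almost every such $g$.
\end{proof}

\section{Proof of Theorems \ref{TH:BBM}, \ref{TH:NLS} and \ref{TH:Euler}}\label{S:end}
By Proposition \ref{P:tame}, Theorem \ref{TH:main} applies to each $\Phi_t$. The measure $\gamma_s\circ\Phi_t$ is carried by $H^r$, by \eqref{T0}.

Suppose that $O_t\cap H^r\subset G_t$ for all $t$. Then $\gamma_s\circ\Phi_t\ll\gamma_s$, and the same statement for $-t$ gives the converse on $O_t$. With Propositions \ref{P:BBM} and \ref{P:NLS}, this proves the positive parts of Theorems \ref{TH:BBM} and \ref{TH:NLS}.

If instead $\gamma_s(G_t)=0$, the absolutely continuous part of $\gamma_s\circ\Phi_t$ vanishes, and $\gamma_s\circ\Phi_t\perp\gamma_s$. It remains to check that $\gamma_s(G_t)=0$ for the times claimed. We consider $t>0$.

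\emph{The BBM equation with $\beta\le1/2$.} Almost every datum is nonconstant, and its solution is then nonconstant at all times. The curve $t\mapsto\int_0^t\partial_x\Phi_\tau u\,d\tau$ has a nonvanishing derivative, so it has finitely many zeros in each compact interval of existence. For rational $T$ and integer $p$, let $Z_{T,p}$ be the set of $u\in O_T\cap H^r$ for which it has at most $p$ zeros in $[0,T]$. By Proposition \ref{P:BBM},
$$
\sum_{0<t\le T}\gamma_s(G_t\cap Z_{T,p})\le p .
$$
So only countably many terms are nonzero. The sets $Z_{T,p}$ with $T>t$ cover almost all of $O_t$. Hence $\gamma_s(G_t)=0$ outside a countable set of times.

\emph{Equation \eqref{NLS} with $d\ge2(\alpha+\kappa)$.} The value $u(x_0)$ is a nondegenerate complex Gaussian, so $\partial_{\bar u}^2\mc P(u)\not\equiv0$ almost surely. By Proposition \ref{P:NLS} and Fubini's theorem, the Borel set $\{(t,u):u\in G_t\}$ is null. Thus $\gamma_s(G_t)=0$ for almost every $t$.

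\emph{The Euler equation.} Fix $t\ne0$ and let $Z=\{u\in H^r:DX_t=\mathrm{Id}\}$. A $C^1$ function of one variable has zero derivative almost everywhere on each of its level sets. Apply this, with Fubini's theorem, along each direction $e_n$ to the entries of $DX_t(x)$, for $x$ in a countable dense set. It follows that at almost every point of $Z$ the derivative of $u\mapsto DX_t$ vanishes in all the directions $e_n$. Proposition \ref{P:Euler}(ii) then gives $\gamma_s(Z)=0$, and Proposition \ref{P:Euler}(i) gives $\gamma_s(G_t)=0$. \qed

\begin{thebibliography}{99}
\bibitem{BL} J. Bedrossian, M. Latocca, \emph{Non-invariance of Gaussian measures under the 2D Euler flow}, preprint (2023).
\bibitem{BS} J. L. Bona, R. Smith, \emph{The initial-value problem for the Korteweg--de Vries equation}, Philos. Trans. Roy. Soc. London A 278 (1975).
\bibitem{Br} B. Bringmann, \emph{Almost sure local well-posedness for a derivative nonlinear wave equation}, Int. Math. Res. Not. (2021).
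\bibitem{CT} J. Coe, L. Tolomeo, \emph{Sharp quasi-invariance threshold for the cubic Szeg\H{o} equation}, preprint (2024).
\bibitem{DNY} Y. Deng, A. R. Nahmod, H. Yue, \emph{Invariant Gibbs measures and global strong solutions for nonlinear Schr\"odinger equations in dimension two}, Ann. of Math. 200 (2024).
\bibitem{EMP} D. G. Ebin, G. Misio\l ek, S. C. Preston, \emph{Singularities of the exponential map on the volume-preserving diffeomorphism group}, Geom. Funct. Anal. 16 (2006).
\bibitem{Fe} J. Feldman, \emph{Equivalence and perpendicularity of Gaussian processes}, Pacific J. Math. 8 (1958).
\bibitem{Fo} J. Forlano, \emph{Improved quasi-invariance result for the periodic Benjamin-Ono-BBM equation}, preprint (2025).
\bibitem{GLT} G. Genovese, R. Luc\`a, N. Tzvetkov, \emph{Transport of Gaussian measures with exponential cut-off for Hamiltonian PDEs}, arXiv:2103.04408.
\bibitem{GLT2} G. Genovese, R. Luc\`a, N. Tzvetkov, \emph{Quasi-invariance of Gaussian measures for the periodic Benjamin-Ono-BBM equation}, Stoch. PDE: Anal. Comp. (2022).
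\bibitem{Gr} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. 97 (1975).
\bibitem{GOTW} T. S. Gunaratnam, T. Oh, N. Tzvetkov, H. Weber, \emph{Quasi-invariant Gaussian measures for the nonlinear wave equation in three dimensions}, arXiv:1808.03158.
\bibitem{Ha} J. H\'ajek, \emph{On a property of normal distributions of any stochastic process}, Czechoslovak Math. J. 8 (1958).
\bibitem{Ho} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968).
\bibitem{KLS} Yu. M. Kabanov, R. Sh. Liptser, A. N. Shiryaev, \emph{On the question of absolute continuity and singularity of probability measures}, Math. USSR Sb. 33 (1977).
\bibitem{KP} T. Kato, G. Ponce, \emph{Commutator estimates and the Euler and Navier--Stokes equations}, Comm. Pure Appl. Math. 41 (1988).
\bibitem{Ku} S. Kusuoka, \emph{The nonlinear transformation of Gaussian measure on Banach space and its absolute continuity I}, J. Fac. Sci. Univ. Tokyo 29 (1982).
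\bibitem{LPS} F. Linares, D. Pilod, J.-C. Saut, \emph{Dispersive perturbations of Burgers and hyperbolic equations I: local theory}, arXiv:1302.7146.
\bibitem{Me} P. Merino, \emph{On the almost sure growth of H\"older norms for the 1d periodic fractional BBM equation}, arXiv:2606.12183.
\bibitem{OST} T. Oh, P. Sosoe, N. Tzvetkov, \emph{An optimal regularity result on the quasi-invariant Gaussian measures for the cubic fourth order nonlinear Schr\"odinger equation}, J. \'Ec. polytech. Math. 5 (2018).
\bibitem{OT} T. Oh, N. Tzvetkov, \emph{Quasi-invariant Gaussian measures for the two-dimensional defocusing cubic nonlinear wave equation}, J. Eur. Math. Soc. 22 (2020).
\bibitem{PTV} F. Planchon, N. Tzvetkov, N. Visciglia, \emph{Transport of Gaussian measures by the flow of the nonlinear Schr\"odinger equation}, Math. Ann. 378 (2020).
\bibitem{Ra} R. Ramer, \emph{On nonlinear transformations of Gaussian measures}, J. Funct. Anal. 15 (1974).
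\bibitem{STX} P. Sosoe, W. J. Trenberth, T. Xiao, \emph{Quasi-invariance of fractional Gaussian fields by nonlinear wave equation with polynomial nonlinearity}, Differential Integral Equations 33 (2020).
\bibitem{ST2} C. Sun, N. Tzvetkov, \emph{Almost sure global nonlinear smoothing for the 2D NLS}, preprint (2025).
\bibitem{ST3} C. Sun, N. Tzvetkov, \emph{Quasi-invariance of Gaussian measures for the 3d energy critical nonlinear Schr\"odinger equation}, preprint (2023).
\bibitem{Tz} N. Tzvetkov, \emph{Quasi-invariant Gaussian measures for one dimensional Hamiltonian PDEs}, Forum Math. Sigma 3 (2015), e28.
\bibitem{UZ} A. S. \"Ust\"unel, M. Zakai, \emph{Transformation of measure on Wiener space}, Springer (2000).
\end{thebibliography}
\end{document}
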